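\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\db}{\bar{\partial}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\Db}{\overline{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Bergman projection on intersection domains]
{Regularity of the Bergman projection and estimates for the Bergman kernel on domains with generic corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bergman projection of an intersection of smooth strictly pseudoconvex domains in $\C^n$ with generic corners is bounded on the Sobolev spaces $W^{s,p}$ for all $s\ge0$ and $1<p<\infty$. We estimate the Bergman kernel and all its derivatives up to the corners. When the faces are only of finite type, we prove Condition R, Kerzman's theorem, and Sobolev estimates of all orders for the canonical solution of $\db$. None of the estimates involves a weight.
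\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary regularity of the Bergman projection, and of the canonical solution of $\db$, on domains with corners. Let $\Omega=\Omega_1\cap\cdots\cap\Omega_m\subset\C^n$, $n\ge2$, where the $\Omega_j=\{\rho_j<0\}$ are smoothly bounded pseudoconvex domains whose boundaries meet transversally. We write $N$ for the $\db$-Neumann operator on $(0,1)$-forms, $P=I-\db^*N\db$ for the Bergman projection, and $K(z,w)$ for the Bergman kernel. Smooth means $C^\infty$, and $\|\cdot\|$ is the $L^2$ norm.

For a single strictly pseudoconvex domain the theory is classical. By Kohn's estimates, $P$ preserves $C^\infty(\overline\Omega)$; this is Condition R of Bell and Ligocka \cite{BL}. Kerzman \cite{Ke} showed that $K$ is smooth off the boundary diagonal, Fefferman \cite{Fe} described its singularity, and Phong and Stein \cite{PS} proved that $P$ is bounded on the $L^p$ Sobolev spaces. For $m>1$ the basic result is the following. It is due to Henkin, Iordan and Kohn \cite{HIK} and Michel and Shaw \cite{MS} for strictly pseudoconvex faces, and to Straube \cite[Theorem 2]{St97} in general.

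\begin{thrm}\label{subell}
Let $\Omega$ be a bounded pseudoconvex domain with piecewise smooth boundary, whose faces meet transversally and lie in pseudoconvex hypersurfaces of finite type. There is $0<\kappa\le1/2$ such that
\[
\|v\|_{W^\kappa(\Omega)}\lesssim\|\db v\|+\|\db^*v\|
\]
for all $(0,1)$-forms $v\in\operatorname{dom}\db\cap\operatorname{dom}\db^*$. If the faces are strictly pseudoconvex, one can take $\kappa=1/2$.
\end{thrm}

On a smooth domain such an estimate implies regularity of all orders \cite{KN}. At a corner it does not. Barrett and Vassiliadou \cite{BV} analyzed the intersection of two balls in $\C^2$, where Sobolev estimates for $P$ fail at the two complex tangencies of the corner; see also \cite{CZ}. The natural hypothesis is therefore that the corners are generic in the following sense.

\begin{defn}
A point $x\in\partial\Omega$ is a \emph{generic corner point} if near $x$ we have $\Omega=\{\rho_1<0,\dots,\rho_k<0\}$, where the $\rho_j$ are smooth, vanish at $x$, and satisfy
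\[
\partial\rho_1\wedge\cdots\wedge\partial\rho_k\ne0\quad\text{at }x.
\]
Here $1\le k\le n$, so smooth points are included. The point is \emph{strictly pseudoconvex} (respectively, \emph{of finite type}) if each $\{\rho_j<0\}$ is strictly pseudoconvex (respectively, pseudoconvex and of finite type) near $x$. The domain has \emph{generic corners} if all its boundary points are generic corner points.
\end{defn}

Examples are $\{|z_1|^2+2|z_2|^2<1\}\cap\{2|z_1|^2+|z_2|^2<1\}$ and all its small perturbations.

Barrett \cite{Ba} and Chakrabarti and Verma \cite{CV} developed Bell's theory on domains with generic corners, and the mapping theorem of \cite{CV} takes Condition R as a hypothesis. As far as we know, Condition R had been verified in the presence of corners only with the help of a product structure or of symmetry. For two strictly pseudoconvex domains in $\C^2$ with generic corners, Ehsani \cite{Eh19} obtained higher order estimates for $N$ in Sobolev spaces weighted by powers of the defining functions. Weights are to be expected for $N$ itself, which is singular at the corners of the bidisc \cite{Eh03}. We show that for $P$ and for the canonical solution they are not needed, in any dimension and for any number of faces.

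\begin{main}\label{mainLp}
Let $\Omega\subset\subset\C^n$ be a domain all of whose boundary points are strictly pseudoconvex generic corner points. For every integer $s\ge0$ and every $1<p<\infty$,
\[
\|Pf\|_{W^{s,p}(\Omega)}\lesssim\|f\|_{W^{s,p}(\Omega)}.
\]
The operator with kernel $|K(z,w)|$ is also bounded on $L^p(\Omega)$.
\end{main}

Fractional $s$ follow by interpolation. The theorem rests on a pointwise estimate. Near a generic corner point put
\begin{gather*}
\Phi_j(z,w)=|\rho_j(z)|+|\rho_j(w)|+|\partial\rho_j(z)\cdot(w-z)|+|w-z|^2,\qquad 1\le j\le k,\\
\Phi=\min_j\Phi_j,\qquad \ell_j=\min(\Phi_j,\Phi^{1/2}).
\end{gather*}

\begin{main}\label{mainK}
Let $\Omega$ be a bounded pseudoconvex domain and $x$ a strictly pseudoconvex generic corner point. There is a neighborhood $U$ of $x$ such that
\begin{equation}\label{Kest}
\big|\partial_z^\alpha\partial_{\bar w}^{\alpha'}K(z,w)\big|
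\le\frac{C_{\alpha,\alpha'}}{\Phi^{\,n-k+|\alpha|+|\alpha'|}\;\ell_1^2\cdots\ell_k^2},
\qquad z,w\in U\cap\Omega,
\end{equation}
for all $\alpha,\alpha'$. For $z=w$ and $\alpha=\alpha'=0$ the two sides are comparable.
\end{main}

For $k=1$ this is the classical bound $\Phi^{-n-1-|\alpha|-|\alpha'|}$. For $k>1$ each face carries its own scale, and the $j$th face stops influencing the bound once $\Phi_j$ exceeds $\Phi^{1/2}$. Nothing but pseudoconvexity is assumed away from $x$. The theorem thus applies to every transversal intersection of strictly pseudoconvex domains, off the non-generic part of its corners.

The $L^2$ theory requires only finite type.

\begin{main}\label{mainL2}
Let $\Omega$ be a bounded pseudoconvex domain and $\Sigma$ the set of its generic corner points of finite type. Let $\varphi,\varphi'\in C_0^\infty(\C^n)$, with $\varphi'=1$ near $\supp\varphi$ and $\supp\varphi\cap\partial\Omega\subset\Sigma$. There is $\kappa>0$ such that for all integers $s\ge0$:
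\begin{enumerate}
\item[i)] $\|\varphi Pf\|_{W^s(\Omega)}\lesssim\|\varphi'f\|_{W^s(\Omega)}+\|f\|$ for functions $f$;
\item[ii)] $\|\varphi\,\db^*Nf\|_{W^{s+\kappa}(\Omega)}\lesssim\|\varphi'f\|_{W^s(\Omega)}+\|f\|$ for $\db$-closed $(0,1)$-forms $f$;
\item[iii)] $K$ is smooth on $(\Omega\cup\Sigma)\times(\Omega\cup\Sigma)$ off the diagonal of $\Sigma$.
\end{enumerate}
If the points of $\supp\varphi\cap\partial\Omega$ are strictly pseudoconvex, one can take $\kappa=1/2$.
\end{main}

In particular Condition R holds when $\Sigma=\partial\Omega$. Consequences for biholomorphic maps and for H\"older estimates of the canonical solution are given in Section \ref{secLp}. By \cite{BV}, genericity cannot be dropped from these theorems. We do not claim that regularity fails at every non-generic corner.

We do not solve the $\db$-Neumann boundary value problem at the corner. In Section \ref{secSetup} we replace $\Omega$ near $x$ by a model domain fibered by totally real tori, so that tangential regularity is measured by Fourier series. In Section \ref{secTang} we show that a slowly varying Fourier multiplier turns the Bergman space through a small angle. This gives genuine estimates for $P$, without elliptic regularization. Commutators with cutoffs then give Main Theorem \ref{mainL2} (Section \ref{secComm}). In Section \ref{secFace} the same argument, with a multiplier adapted to one face, gives a scale invariant estimate for that face. These estimates are combined in Section \ref{secKernel}.

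Several ingredients are adapted from the smooth theory: the gain of the normal component in Lemma \ref{normal}, the localization of the kernel (compare \cite{Fe,En}), the passage from $L^2$ to pointwise estimates by scaling \cite{Ke,Mc,NRSW}, and Bell's integration by parts \cite{Be}, which Barrett \cite{Ba} carried over to corners. Conjugation of $P$ by weights in the space variable, rather than the frequency, is used in \cite{BC}.

\section{Setup on a model domain}\label{secSetup}

Our statements are invariant under complex affine changes of coordinates. For $\db^*Nf$ this is because it is the solution of $\db u=f$ orthogonal to the holomorphic functions.

\begin{lemma}\label{model}
Let $x$ be a generic corner point of finite type. In suitable affine coordinates with $x=0$, there are a bounded pseudoconvex domain $D\subset\Omega$, which coincides with $\Omega$ near $0$, and a diffeomorphism $(\theta,y):\Db\to\mathbb T^n\times[0,1]^n$ such that:
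\begin{enumerate}
\item[i)] $\partial y_1\wedge\cdots\wedge\partial y_n\ne0$ on $\Db$;
\item[ii)] for $j\le k$, $y_j$ is a positive multiple of $-\rho_j$ near $0$, while $0<y_j(0)<1$ for $j>k$;
\item[iii)] the $2n$ faces of $D$ lie in pseudoconvex hypersurfaces of finite type. If $x$ is strictly pseudoconvex, they have defining functions which are strictly plurisubharmonic and nonpositive on $\Db$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the local form of the theorem of Diederich and Forn\ae ss \cite{DF}, we may choose the $\rho_j$ and an integer $r\ge1$ so that $-(-\rho_j)^{1/r}$ is strictly plurisubharmonic on $\{\rho_j<0\}$ near $x$. In the strictly pseudoconvex case we take $\rho_j$ strictly plurisubharmonic and $r=1$. Choose affine coordinates with $x=0$ and $\rho_j=\re z_j+O(|z|^2)$. After a dilation, $\rho_j$ is replaced by $\rho_j^\epsilon(z)=\epsilon^{-1}\rho_j(\epsilon z)$.

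Let $g\ge0$ be a smooth radial convex function on $\C$, of superlinear growth, which vanishes exactly on the closed disc of radius $4$. Put
\begin{align*}
\sigma_j&=\rho_j^\epsilon+g(z_j)^r,&&1\le j\le k,\\
\sigma_j&=\re z_j-1+g(z_j)^r+\epsilon|z|^2,&&k<j\le n,\\
\sigma_{n+j}&=\epsilon|z|^2-\log|z_j+2|,&&1\le j\le n.
\end{align*}
As $\epsilon\to0$, $\sigma_j$ and $\sigma_{n+j}$ converge with all derivatives to functions $\sigma_j^0$ and $\sigma_{n+j}^0$ of $z_j$ alone. These define an annular region $G_j\subset\C$, namely a smooth bounded convex domain with the closed disc $|z_j+2|\le1$ removed. Let $D$ be the set where all $\sigma_i<0$, inside a fixed small neighborhood of $\prod\overline G_j$.

Choose diffeomorphisms $(\theta_j,y_j^0):\overline G_j\to\mathbb T\times[0,1]$ with $y_j^0=0$ on the outer curve. Then $y_j^0=-a_j\sigma_j^0$ and $1-y_j^0=-a_j'\sigma_{n+j}^0$ with smooth positive $a_j,a_j'$. Extend $\theta_j,a_j,a_j'$ to a neighborhood of $\overline G_j$ and set
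\[
y_j=\frac{a_j\sigma_j}{a_j\sigma_j+a_j'\sigma_{n+j}}.
\]
For small $\epsilon$ the map $(\theta,y)$ is close to the product of the planar maps. It is therefore a diffeomorphism satisfying i) and ii). Clearly $D\subset\Omega$, with equality near $0$.

All the $\sigma_i$ are strictly plurisubharmonic, except possibly for $i\le k$ in the finite type case. In that case, at points of $\{\sigma_i=0\}$ where $g(z_i)>0$, the function $g(z_i)-(-\rho_i^\epsilon)^{1/r}$ is a strictly plurisubharmonic defining function. At the other points $\sigma_i$ and $\rho_i^\epsilon$ have the same Taylor series. This proves iii) and the pseudoconvexity of $D$.
\end{proof}

From now on $P$ denotes the Bergman projection of $D$, and $Q=I-P$. We write $P_\Omega$ and $K_\Omega$ for the objects belonging to $\Omega$. We let $\kappa$ be the exponent of Theorem \ref{subell} for $D$.

Let $Z_1,\dots,Z_n$ be the $(1,0)$ vector fields with $Z_jy_l=\delta_{jl}$. Then
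\begin{equation}\label{fields}
\Zb_j=\frac{\partial}{\partial y_j}+b_j(\theta,y)\cdot\partial_\theta,
\qquad \db u=\sum_j\Zb_ju\;\db y_j .
\end{equation}
The real fields $T_j=i(Z_j-\Zb_j)$ and the brackets $[Z_j,\Zb_j]$ annihilate $y$, so they involve only $\theta$-derivatives. By \eqref{fields} and induction we have:
\begin{equation}\label{nonchar}
\parbox{0.83\textwidth}{every derivative of $u$ of order $s$ is a combination, with smooth coefficients, of $\theta$-derivatives of $u$ of order $\le s$ and of derivatives of $\db u$ of order $<s$.}
\end{equation}

Write $dV=\omega\,d\theta\,dy$, and let $\widehat u(\xi,y)$, $\xi\in\mathbb Z^n$, be the Fourier coefficients of $\omega^{1/2}u$ in $\theta$. For a real function $\beta(\xi)$ of polynomial growth, define $E_\beta$ by $\widehat{E_\beta u}=\beta\,\widehat u$. This operator preserves $C^\infty(\Db)$ and is symmetric on $L^2(D)$. For $\beta>0$ we put
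\[
\|u\|_\beta=\|E_\beta u\|,
\]
and denote the corresponding space by $H(\beta)$. Its dual is $H(1/\beta)$. With $\Lambda(\xi)=1+|\xi|$, the $H(\Lambda^t)$ are the tangential Sobolev spaces, and $W^t(D)\subset H(\Lambda^t)$ for $t\ge0$.

Since $\db$ has closed range, for each $f\in L^2(D)$ there is a unique $\db$-closed form $v=\sum v_a\,d\bar z_a\in\operatorname{dom}\db^*$ with $\db^*v=Qf$. Define
\[
V_jf=\sum_av_a\frac{\partial y_j}{\partial z_a}.
\]
By Theorem \ref{subell}, $V_j:L^2\to H(\Lambda^\kappa)$ is bounded, and so is $V_j^*:H(\Lambda^{-\kappa})\to L^2$. For $u\in\operatorname{dom}\db$ we have $(Qu,f)=(\db u,v)=\sum_j(\Zb_ju,V_jf)$, that is,
\begin{equation}\label{rep}
Qu=\sum_jV_j^*\Zb_ju .
\end{equation}

The function $V_jf$ is the normal component of $v$ on the faces $y_j=0$ and $y_j=1$. It gains a full derivative in one direction.

\begin{lemma}\label{normal}
If $x$ is strictly pseudoconvex, then $\|T_jV_jf\|\lesssim\|f\|$.
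\end{lemma}

\begin{proof}
The Kohn--Morrey inequality and its twisted form hold on every bounded pseudoconvex domain \cite[Corollary 2.13]{St10}. They give
\[
\sum_{a,c}\Big\|\frac{\partial v_a}{\partial\bar z_c}\Big\|^2\le\|f\|^2,
\qquad
\int_De^{b}\sum_{a,c}\frac{\partial^2b}{\partial z_a\partial\bar z_c}v_a\bar v_c\,dV\le\|f\|^2
\]
for $b\in C^2(\Db)$ with $b\le0$. Take $b=e^{\lambda\sigma}-1$, where $\lambda$ is large and $\sigma$ is $\sigma_j$ or $\sigma_{n+j}$. The function $F=V_jf$ is a smooth multiple of $\sum v_a\,\partial\sigma/\partial z_a$, up to an error $O(|\sigma||v|)$. Hence
\begin{equation}\label{strip}
\lambda^2\int_{\{\min(y_j,1-y_j)<1/\lambda\}}|F|^2\,dV\lesssim\|f\|^2 .
\end{equation}
Let $\vartheta_\lambda\in C_0^\infty(0,1)$ satisfy $0\le\vartheta_\lambda\le1$, $\vartheta_\lambda=1$ on $[1/\lambda,1-1/\lambda]$, and $|\vartheta_\lambda'|\lesssim\lambda$. Put $F_\lambda=F\prod_l\vartheta_\lambda(y_l)$. This function has compact support and $\db F_\lambda\in L^2$, so it lies in $W^1$. The field $\Zb_j$ annihilates $\vartheta_\lambda(y_l)$ for $l\ne j$. Thus \eqref{strip} gives $\|\Zb_jF_\lambda\|\lesssim\|f\|$ uniformly in $\lambda$. Integrating by parts twice,
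\[
\|Z_jF_\lambda\|^2\lesssim\|\Zb_jF_\lambda\|^2+\big|([Z_j,\Zb_j]F_\lambda,F_\lambda)\big|+\|F_\lambda\|^2
\lesssim\|f\|^2+\|F_\lambda\|_{\Lambda^{1/2}}^2 .
\]
Since the cutoff depends only on $y$, we have $\|F_\lambda\|_{\Lambda^{1/2}}\le\|F\|_{\Lambda^{1/2}}\lesssim\|f\|$. So $\|T_jF_\lambda\|\lesssim\|f\|$, and we let $\lambda\to\infty$.
\end{proof}

\section{Tangential estimates for the Bergman projection}\label{secTang}

\begin{defn}
A positive locally Lipschitz function $\beta$ on $\mathbb R^n$ is \emph{$M$-temperate} if $\beta(\xi+q)\le\Lambda(q)^M\beta(\xi)$ for all $\xi,q$. It is \emph{$(\eta,M)$-slow} if in addition
\[
|\nabla\log\beta|\le\eta\Lambda^{\kappa-1}\quad\text{almost everywhere.}
\]
\end{defn}

For $0<h\le1$ we have $h/(1+h|\xi|)\le\min(h,\Lambda^{-1})$. Therefore
\begin{equation}\label{isoweight}
(1+h|\xi|)^t\quad\text{is }(|t|h^\kappa,|t|)\text{-slow.}
\end{equation}
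We define $R_j^\beta=E_\beta\Zb_jE_\beta^{-1}-\Zb_j$, so that
\begin{equation}\label{commute}
\Zb_jE_\beta u=E_\beta\Zb_ju-R_j^\beta E_\beta u .
\end{equation}

\begin{lemma}\label{Rbound}
If $\beta$ is $(\eta,M)$-slow and $\beta'$ is $M'$-temperate, then
\[
\|R_j^\beta u\|_{\beta'\Lambda^{-\kappa}}\le C_{M,M'}\,\eta\,\|u\|_{\beta'} .
\]
Moreover, \eqref{rep} holds for every $u\in L^2(D)$ with $\Zb_1u,\dots,\Zb_nu\in H(\Lambda^{-\kappa})$.
\end{lemma}

\begin{proof}
We have $\omega^{1/2}\Zb_j\omega^{-1/2}=\partial/\partial y_j+b_j\cdot\partial_\theta+c_j$ with $c_j$ smooth, and $\partial/\partial y_j$ commutes with Fourier multipliers. So $R_j^\beta$ acts for each $y$ separately. It sends the frequency $\xi$ to $\xi+q$ with coefficient
\[
\big(i\,b_{j,q}(y)\cdot\xi+c_{j,q}(y)\big)\Big(\frac{\beta(\xi+q)}{\beta(\xi)}-1\Big),
\]
where $b_{j,q}$ and $c_{j,q}$ are the Fourier coefficients of $b_j$ and $c_j$. By Peetre's inequality and $|e^a-1|\le|a|e^{|a|}$, the second factor is at most $\eta\Lambda(\xi)^{\kappa-1}\Lambda(q)^{M+2}$ in modulus. The product is therefore $O(\eta\Lambda(\xi)^\kappa\Lambda(q)^{-L})$ for every $L$. Young's inequality gives the first assertion.

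For the second, let $u_h=E_\beta u$ with $\beta=(1+h|\xi|)^{-1}$. Then $u_h\in H(\Lambda)$, so \eqref{commute} and the first assertion show that $u_h\in\operatorname{dom}\db$. By \eqref{isoweight}, $\|R_j^\beta u_h\|_{\Lambda^{-\kappa}}\lesssim h^\kappa\|u\|$. Hence $u_h\to u$ in $L^2$ and $\Zb_ju_h\to\Zb_ju$ in $H(\Lambda^{-\kappa})$ as $h\to0$. We pass to the limit in \eqref{rep}.
\end{proof}

The next lemma takes the place of elliptic regularization.

\begin{lemma}\label{gap}
Let $P$ be the orthogonal projection of a Hilbert space onto a closed subspace $A$, let $Q=I-P$, and let $E$ be a bounded, positive, invertible operator. Suppose
\[
\|QE^tf\|\le\tfrac14\|E^tf\|\qquad\text{for }f\in A,\ -1\le t\le1 .
\]
Then $\|PEu\|\le\frac14\|Eu\|$ for $u\perp A$. Moreover, for every $u$, both $\|EPu\|$ and $\|EQu\|$ are at most $2\|Eu\|$.
\end{lemma}

\begin{proof}
The orthogonal projection onto $E^tA$ is $\Pi_t=E^t(PE^{2t}|_A)^{-1}PE^t$, which is norm continuous in $t$. As for any two orthogonal projections,
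\[
\|P-\Pi_t\|=\max\big(\|Q\Pi_t\|,\|(I-\Pi_t)P\|\big)\le1 .
\]
If this number is less than $1$, then $P:E^tA\to A$ and its adjoint $\Pi_t:A\to E^tA$ are invertible. Their inverses have equal norms, which means that $\|Q\Pi_t\|=\|(I-\Pi_t)P\|$. By the hypothesis, $\|P-\Pi_t\|$ therefore lies in $[0,\frac14]\cup\{1\}$. It vanishes at $t=0$, so it is at most $\frac14$ for all $|t|\le1$.

If $u\perp A$, then $Eu\perp E^{-1}A$. Hence $\|PEu\|=\|(P-\Pi_{-1})Eu\|\le\frac14\|Eu\|$. If also $f\in A$, then
\[
|(Ef,Eu)|\le\|Ef\|\,\|PEu\|+\|QEf\|\,\|Eu\|\le\tfrac12\|Ef\|\,\|Eu\| .
\]
Thus $\|Ef\|^2+\|Eu\|^2\le2\|E(f+u)\|^2$, which gives the last assertion.
\end{proof}

\begin{thrm}\label{tang}
For every $M$ there is $\eta>0$ such that, for every $(\eta,M)$-slow $\beta$ and every $u\in L^2(D)$,
\begin{align}
\|Pu\|_\beta&\le2\|u\|_\beta&&\text{if }u\in H(\beta),\label{Pbeta}\\
\|Qu\|_\beta&\le2\sum_j\|V_j^*E_\beta\Zb_ju\|&&\text{if all }\Zb_ju\in L^2\cap H(\beta\Lambda^{-\kappa}).\label{Qbeta}
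\end{align}
\end{thrm}

\begin{proof}
By Lemma \ref{Rbound} we can choose $\eta$ so that $\sum_jV_j^*R_j^\beta$ has norm at most $\frac14$ on $L^2$ for all $(\eta,M)$-slow $\beta$.

Assume first that $\beta$ and $1/\beta$ are bounded, and put $E=E_\beta$. The weights $\beta^t$, $|t|\le1$, are also $(\eta,M)$-slow. If $f\in L^2(D)$ is holomorphic, then \eqref{rep} and \eqref{commute} give
\[
QE^tf=-\sum_jV_j^*R_j^{\beta^t}E^tf .
\]
So Lemma \ref{gap} applies to the Bergman space, and \eqref{Pbeta} follows. The same lemma, together with \eqref{rep}, \eqref{commute} and $\Zb_jQu=\Zb_ju$, gives
\[
\tfrac34\|EQu\|\le\|QEQu\|\le\sum_j\|V_j^*E\Zb_ju\|+\tfrac14\|EQu\| .
\]
This proves \eqref{Qbeta}.

In general, the weights $\max(1/i,\min(\beta,i))$ are $(\eta,M)$-slow. We let $i\to\infty$, using Fatou's lemma on the left-hand sides and dominated convergence on the right.
\end{proof}

Using the weights \eqref{isoweight} with $h$ small, we obtain for every real $t$
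\begin{equation}\label{iso}
\|Pu\|_{\Lambda^t}\lesssim\|u\|_{\Lambda^t},\qquad
\|Qu\|_{\Lambda^{t+\kappa}}\lesssim\sum_j\|\Zb_ju\|_{\Lambda^t}.
\end{equation}
By \eqref{nonchar}, $P$ is therefore bounded on $W^s(D)$ for all integers $s\ge0$. In particular it preserves $C^\infty(\Db)$.

\section{Commutators and local regularity}\label{secComm}

\begin{lemma}\label{comm}
Let $\nu\ge1$ be a temperate weight and let $\chi\in C^\infty(\Db)$ be real. Suppose that, for every real $t$, the operator $P$ and multiplication by $\chi$ are bounded in the norm $\|\cdot\|_{\nu^t}$, and that
\begin{equation}\label{hyp}
\|Qu\|_{\nu^{t+\kappa}}\lesssim\|u\|_{\nu^t}+\|g\|_{\nu^t}
\quad\text{whenever }u,g\in C^\infty(\Db),\ \db u=g\,\db\chi .
\end{equation}
Then for every integer $m\ge0$ and every $f\in L^2(D)$ with $\chi f=0$,
\[
\|\chi^mPf\|_{\nu^{m\kappa}}\le C_m\|f\| ,
\]
where $C_m$ depends only on $m$ and on the constants in the hypotheses.
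\end{lemma}

\begin{proof}
Say that an operator on $C^\infty(\Db)$ \emph{gains} $a$ if it is bounded from $\|\cdot\|_{\nu^t}$ to $\|\cdot\|_{\nu^{t+a}}$ for all $t$. This property passes to adjoints. Let $P_0=P$ and $P_m=[\chi,P_{m-1}]$, so that $P_m$ has kernel $(\chi(z)-\chi(w))^mK(z,w)$. We show by induction that $P_m$ gains $m\kappa$.

By the induction hypothesis, $P_{m-1}$ and hence $P_m$ gain $(m-1)\kappa$. Also
\[
\db P_mf=m\,(P_{m-1}f)\,\db\chi .
\]
So $QP_m$ gains $m\kappa$ by \eqref{hyp}. Since $P_m^*=(-1)^mP_m$, the same holds for $P_mQ$. The Leibniz rule applied to $P=P^2$ gives $P_m=\sum_i\binom miP_iP_{m-i}$. Multiplying on both sides by $P$, we find
\[
PP_mP=-\sum_{0<i<m}\binom mi PP_iP_{m-i}P ,
\]
which gains $m\kappa$. As $P_m=QP_m+PP_mQ+PP_mP$, the induction is complete.

By density, $P_m:L^2\to H(\nu^{m\kappa})$ is bounded. If $\chi f=0$, then $P_mf=\chi^mPf$.
\end{proof}

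By \eqref{iso}, the lemma applies to $\nu=\Lambda$ and every $\chi$. Together with \eqref{nonchar} and Sobolev's lemma this shows that, for disjoint compact sets $F,F'\subset\Db$ and every $s$,
\begin{equation}\label{pseudolocal}
\sup_{F\cap D}|\nabla^sPf|\lesssim\|f\|\qquad\text{if }\supp f\subset F' .
\end{equation}

\begin{proof}[Proof of Main Theorem \ref{mainL2}]
Interior estimates are standard, so we work near a point $x=0$ of $\Sigma$. Let $\chi$ be a real cutoff, equal to $1$ near $0$ and supported in a neighborhood in which $D$ and $\Omega$ coincide. For i) and ii) we also take it supported where $\varphi'=1$.

Let $u\in L^2(\Omega)$ be orthogonal to the holomorphic functions. Then $u=\db^*v$ on $\Omega$, with $\|v\|\lesssim\|u\|$. For holomorphic $g\in L^2(D)$ we have $(g,\chi u)_D=(\chi g,u)_\Omega=(g\,\db\chi,v)_\Omega$. Hence
\begin{equation}\label{locorth}
P(\chi u)=P\Big(\sum_av_a\frac{\partial\chi}{\partial z_a}\Big).
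\end{equation}
Apply this to $u=f-P_\Omega f$. Since $P_\Omega f$ is holomorphic on $D$, we get
\[
P_\Omega f-P(\chi f)=P\Big((1-\chi)P_\Omega f-\sum_av_a\frac{\partial\chi}{\partial z_a}\Big)\quad\text{on }D .
\]
The function in parentheses vanishes near $0$. By \eqref{pseudolocal} there is a neighborhood $U$ of $0$ such that
\begin{equation}\label{loc}
\sup_{U\cap D}\big|\nabla^s\big(P_\Omega f-P(\chi f)\big)\big|\le C_s\|f\|_{L^2(\Omega)}\qquad\text{for all }s .
\end{equation}
Since $P$ is bounded on $W^s(D)$, this proves i).

By duality, \eqref{loc} says that $\partial_z^\alpha\big(K_\Omega(z,\cdot)-\chi K(z,\cdot)\big)$ is bounded in $L^2(\Omega)$ for $z\in U\cap D$. A function on a product of Lipschitz domains is smooth up to the boundary if all its pure derivatives in each factor are in $L^2$. To see this, apply Stein's extension operator in each variable and take Fourier transforms. We use this locally, together with the Hermitian symmetry of the kernels. Taking $\chi$ to vanish near a second point of $\Omega\cup\Sigma$, we obtain iii). We also obtain:
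\begin{equation}\label{Kloc}
K_\Omega-K\text{ is smooth up to the boundary near }(0,0).
\end{equation}

For ii), let $u=\db^*Nf$. Suppose that $u\in H(\Lambda^t)$ near $\supp\chi$ for some $0\le t\le s$. Then $\db(\chi u)=\chi f+u\,\db\chi\in H(\Lambda^t)$, and so $Q(\chi u)\in H(\Lambda^{t+\kappa})$ by \eqref{iso}. By \eqref{locorth} and \eqref{pseudolocal}, $P(\chi u)$ is smooth in the interior of $\{\chi=1\}$. Thus $u$ is locally in $H(\Lambda^{t+\kappa})$ there. We start from $t=0$ and use finitely many nested cutoffs, all equal to $1$ near a fixed closed ball about $0$. This gives $u\in H(\Lambda^{s+\kappa})$ near that ball.

Now let $F=\chi\,\partial^\alpha u$, where $\partial^\alpha$ is a Euclidean derivative of order at most $s$ and $\chi$ is supported in the ball. By \eqref{nonchar}, $F\in H(\Lambda^\kappa)$ and $\db F\in L^2$. Hence $\nabla_yF\in H(\Lambda^{\kappa-1})$. We sum the squares of the interpolation inequalities
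\[
\|\widehat F(\xi,\cdot)\|_{W^\kappa((0,1)^n)}\lesssim\Lambda(\xi)^\kappa\|\widehat F(\xi,\cdot)\|+\Lambda(\xi)^{\kappa-1}\|\nabla_y\widehat F(\xi,\cdot)\| .
\]
This shows that $F$ has $\kappa$ derivatives in $y$ as well as in $\theta$, so $F\in W^\kappa(D)$. All the norms are bounded by a multiple of $\|\varphi'f\|_{W^s}+\|f\|$. A finite covering of $\supp\varphi$ completes the proof.
\end{proof}

\section{Scale invariant estimates for a single face}\label{secFace}

From now on $x=0$ is strictly pseudoconvex, so $\kappa=1/2$. For $j\le k$ put
\[
d_j(z,w)=|w-z|^2+|\partial y_j(z)\cdot(w-z)| .
\]

\begin{thrm}\label{face}
There is $\ell_0>0$ such that the following holds for $j\le k$, $0<\ell\le\ell_0$, and $z\in D$ with $|z|\le\ell_0$. If $f\in L^2(D)$ vanishes on $\{d_j(z,\cdot)<4\ell\}$, then for all integers $L\ge0$
\[
\big\|(\ell T_j)^LPf\big\|_{L^2(D\cap\{d_j(z,\cdot)<\ell\})}\le C_L\|f\| ,
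\]
with $C_L$ independent of $z$ and $\ell$.
\end{thrm}

\begin{proof}
Fix $j$. By the flow box theorem, with $y$ as a parameter, there is a local change of the variables $\theta$, tangent to the identity at $0$, which gives $T_j$ constant coefficients. Cutting it off in a small neighborhood produces a global change of $\theta$. The preceding sections hold for any choice of $\theta$. We may thus assume that $T_j=e\cdot\partial_\theta$, $e\in\mathbb R^n$, on the support of a fixed real cutoff $\phi$ which equals $1$ near $0$. Put
\[
\mu(\xi)=|e\cdot\xi|+\Lambda(\xi)^{1/2},\qquad\nu=1+\ell\mu .
\]
Lemma \ref{normal} gives $\|\phi V_jf\|_\mu\lesssim\|f\|$. By duality,
\begin{equation}\label{dual}
\|V_j^*(\phi G)\|\lesssim\|G\|_{1/\mu},\qquad\|V_l^*G\|\lesssim\|G\|_{\Lambda^{-1/2}}\quad\text{for all }l .
\end{equation}

Let $\psi(w)=\partial y_j(z)\cdot(w-z)$ and
\[
\chi(w)=\chi_0\big(|w-z|^2/\ell\big)\,\chi_0\big(|\psi(w)|/\ell\big),
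\]
where $\chi_0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Then $\chi=1$ where $d_j(z,\cdot)<\ell$, and $\chi=0$ where $d_j(z,\cdot)\ge4\ell$. We choose $\ell_0\le1$ so that $\phi=1$ on $\supp\chi$. It suffices to verify the hypotheses of Lemma \ref{comm} uniformly in $z$ and $\ell$. Indeed, $\nu\ge1+\ell|e\cdot\xi|$, so the theorem then follows from the case $m=2L$ of that lemma.

\emph{Boundedness of $P$.} For $0<h\le1$ let
\[
\nu_h=1+h\ell|e\cdot\xi|+h^{1/2}\ell\Lambda^{1/2}.
\]
Then $h\nu\le\nu_h\le\nu$. Since $\nu_h\ge h^{1/2}\ell\Lambda^{1/2}$, we also have
\begin{equation}\label{nuh}
|\nabla\nu_h|\le h\ell|e|+h^{1/2}\ell\Lambda^{-1/2}\le Ch^{1/2}\min\big(\ell,\ \nu_h\Lambda^{-1/2}\big).
\end{equation}
So for small $h$ the weight $\nu_h^t$ is $(C|t|h^{1/2},|t|)$-slow. We choose $h$ depending only on $t$. Then \eqref{Pbeta} shows that $P$ is bounded in $\|\cdot\|_{\nu^t}$, uniformly in $\ell$.

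\emph{Multipliers.} Suppose that
\begin{equation}\label{mult}
|\partial_\theta^\alpha a|\le C_\alpha\ell^{-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
Divide frequency space into cubes of side $1/\ell$, with corresponding projections $\pi_q$, $q\in\mathbb Z^n$. The operator $\pi_qa\pi_{q'}$ does not change if we subtract from $a$ a trigonometric polynomial of degree less than the distance between the two cubes. Jackson's approximation theorem therefore gives $\|\pi_qa\pi_{q'}\|\le C_L\Lambda(q-q')^{-L}$ for all $L$. Since $\nu(\xi')\le(1+C\ell|\xi'-\xi|)\nu(\xi)$, Schur's test shows that multiplication by $a$ is uniformly bounded in $\|\cdot\|_{\nu^t}$.

The function $\psi$ is holomorphic, and $Z_l\psi=\delta_{jl}+O(\ell^{1/2})$ on $\supp\chi$. It follows that \eqref{mult} is satisfied by $\chi$, by $\ell\,\Zb_j\chi$, and by $\ell^{1/2}\,\Zb_l\chi$ for $l\ne j$.

\emph{The gain.} To prove \eqref{hyp} it now suffices to show that
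\begin{equation}\label{gain}
\|Qu\|_{\nu^{t+1/2}}\lesssim\|u\|_{\nu^t}+\ell\|\Zb_ju\|_{\nu^t}+\ell^{1/2}\sum_{l\ne j}\|\Zb_lu\|_{\nu^t}
\end{equation}
for $u\in C^\infty(\Db)$ with $\Zb_ju=\phi\,\Zb_ju$. Fix $h$, depending only on $t$, so that Theorem \ref{tang} applies to $\beta=\nu_h^{t+1/2}$. Let $\gamma=1-1/\nu_h$, and split
\[
u=u'+u'',\qquad u'=E_\gamma u,\quad u''=E_{1/\nu_h}u .
\]
We have $\|Qu''\|_\beta\lesssim\|u''\|_\beta\lesssim\|u\|_{\nu^t}$. By \eqref{commute},
\[
\Zb_lu'=E_\gamma\Zb_lu+R_l^{1/\nu_h}u'' .
\]
Hence \eqref{Qbeta} and Lemma \ref{Rbound} give
\[
\|Qu'\|_\beta\lesssim\sum_l\|V_l^*E_{\beta\gamma}\Zb_lu\|+\|u''\|_\beta .
\]
Note that $0\le\gamma\le\min(1,\ell\mu/\nu_h)$ and $\mu\lesssim\Lambda$. In particular $\gamma\lesssim(\ell\Lambda/\nu)^{1/2}$. By \eqref{dual}, a term with $l\ne j$ is thus at most $C\ell^{1/2}\|\Zb_lu\|_{\nu^t}$.

For $l=j$ put $G=\Zb_ju=\phi G$ and write
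\[
E_{\beta\gamma}G=\phi E_{\beta\gamma}G+[E_{\beta\gamma},\phi]G .
\]
By \eqref{dual}, the first part contributes at most $C\|G\|_{\beta\gamma/\mu}\lesssim\ell\|G\|_{\nu^t}$. By \eqref{nuh}, the gradient of $\beta\gamma=\nu_h^{t+1/2}-\nu_h^{t-1/2}$ is $O(\ell\nu^t)$. So $[E_{\beta\gamma},\phi]$ sends the frequency $\xi$ to $\xi+q$ with a coefficient $O(\ell\nu(\xi)^t\Lambda(q)^{-L})$ for every $L$. Young's inequality gives $\|[E_{\beta\gamma},\phi]G\|\lesssim\ell\|G\|_{\nu^t}$. This proves \eqref{gain}.
\end{proof}

\section{The Bergman kernel on intersection domains}\label{secKernel}

We prove the upper bound \eqref{Kest}. By \eqref{Kloc} we may work with the kernel $K$ of $D$. Replacing $-\rho_j$ by $y_j$ changes $\Phi_j$ only by a bounded factor, so we take
\[
\Phi_j=y_j(z)+y_j(w)+d_j,\qquad d_j=d_j(z,w).
\]
Fix $z,w\in D$ near $0$. All constants below are independent of $z$ and $w$. Setting $\ell_j=\Phi^{1/2}$ for $j>k$, we have
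\begin{equation}\label{scales}
\Phi\le\ell_j\le\Phi^{1/2}\quad(1\le j\le n),\qquad|z-w|\le\Phi^{1/2}.
\end{equation}

By Taylor's formula, $|y_j(z)-y_j(w)|\le C_0d_j$ for some $C_0\ge1$. Let
\[
J=\{j\le k:\ d_j\ge\Phi_j/(4C_0)\}.
\]
If $j\le k$ and $j\notin J$, then $y_j(z),y_j(w)\ge\ell_j/4$, so the $j$th face is not seen at the scale $\ell_j$. If $j\in J$, then $\Phi_j\lesssim d_j\lesssim|z-w|\le\Phi^{1/2}$, and so $\ell_j\simeq d_j$.

\emph{Rescaling.} We regard $Z_l(z)$ as a vector in $\C^n$ and define
\[
B_z\zeta=\sum_l\ell_l\zeta_lZ_l(z),\qquad B_w\zeta=\sum_l\ell_l\zeta_lZ_l(w).
\]
Then $|B_z\zeta|\lesssim\Phi^{1/2}|\zeta|$ and $\partial y_j(z)\cdot B_z\zeta=\ell_j\zeta_j$. By \eqref{scales},
\[
y_j(z+B_z\zeta)=y_j(z)+\ell_j\big(2\re\zeta_j+O(|\zeta|^2)\big).
\]
The same holds at $w$. Hence, for suitable constants $c_1$ and $C_1$, the maps $\zeta\mapsto z+B_z\zeta$ and $\zeta\mapsto w+B_w\bar\zeta$ both send
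\[
\mathcal R=\{\zeta\in\C^n:\ |\zeta|<c_1,\ \re\zeta_j>C_1|\zeta|^2\text{ for }j\in J\}
\]
into $D$. Put
\[
F(\zeta,\zeta')=\ell_1^2\cdots\ell_n^2\;K\big(z+B_z\zeta,\ w+B_w\overline{\zeta'}\big).
\]
This function is holomorphic on $\mathcal R\times\mathcal R$, and also in some neighborhood of the origin. We have $\|B_z^{-1}\|,\|B_w^{-1}\|\lesssim\Phi^{-1}$ and $\ell_1^2\cdots\ell_n^2=\Phi^{n-k}\ell_1^2\cdots\ell_k^2$. So \eqref{Kest} will follow from
\begin{equation}\label{goal}
|\partial^\alpha F(0)|\le C_\alpha\qquad\text{for all }\alpha .
\end{equation}

Both maps have real Jacobian comparable to $\ell_1^2\cdots\ell_n^2$ in modulus. Since $P$ is bounded on $L^2$, the kernel $F$ defines a uniformly bounded operator on $L^2(\mathcal R)$. If $J$ is empty, then $\mathcal R$ is a ball. Testing on characteristic functions of balls and using the mean value property, we see that $F$ is bounded near $0$, and \eqref{goal} follows from Cauchy's estimates. We assume from now on that $J\ne\emptyset$.

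\emph{The estimates from the faces.} Let $j\in J$. For $|\zeta|\le1$, \eqref{scales} gives
\[
d_j(z,z+B_z\zeta)\lesssim\ell_j|\zeta|,\qquad
|d_j(z,w+B_w\bar\zeta)-d_j|\lesssim\ell_j|\zeta| .
\]
Let $\ell=d_j/8$, which is comparable to $\ell_j$. If $c_1$ is small, the first image of $\mathcal R$ lies in $\{d_j(z,\cdot)<\ell\}$ and the second in $\{d_j(z,\cdot)>4\ell\}$. Thus Theorem \ref{face} applies.

In the coordinates $\zeta$ we have
\[
\ell_jZ_j=\sum_l\frac{\ell_j}{\ell_l}\big(\partial y_l(z)\cdot Z_j(z+B_z\zeta)\big)\frac{\partial}{\partial\zeta_l}.
\]
The coefficients equal $\delta_{jl}$ at $\zeta=0$. Their derivatives of positive order are $O(\ell_j\Phi^{1/2}/\ell_l)$, which is $O(1)$ by \eqref{scales}. On holomorphic functions, $(-i\ell_jT_j)^L$ therefore acts as an operator
\[
\mathcal L_j=\partial_{\zeta_j}^L+\sum_{|\alpha|\le L}c_\alpha(\zeta)\,\partial_\zeta^\alpha,
\]
where the $c_\alpha$ are bounded and $c_\alpha=O(|\zeta|)$ for $|\alpha|=L$. By Theorem \ref{face}, the kernel $\mathcal L_jF$ defines a uniformly bounded operator on $L^2(\mathcal R)$. Since $K$ is Hermitian and $d_j(w,z)\simeq d_j$, the same holds with the roles of $\zeta$ and $\zeta'$ interchanged.

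\emph{Passage to the vertex.} Write $X=(\zeta,\zeta')\in\C^{2n}$ and $J'=J\cup(n+J)$. Let $\mathbf v$ be the sum of the coordinate vectors with indices in $J'$, and let
\[
\Gamma_c=\bigcup_{0<t<c}\{X:|X-t\mathbf v|<ct\}.
\]
For small $c$ we have $\Gamma_c\subset\mathcal R\times\mathcal R$. Each $X\in\Gamma_{c/2}$ is the center of a ball in $\Gamma_c$ of radius comparable to $|X|$. Moreover, for $0\le t\le c/2$ we have $X+t\mathbf v\in\Gamma_c$ and $|X+t\mathbf v|\simeq|X|+t$.

We claim that for every $a\in\frac12+\mathbb Z$ there is $c>0$ such that
\begin{equation}\label{boot}
|\partial^\alpha F(X)|\le C_{a,\alpha}\big(1+|X|^{a-|\alpha|}\big)\qquad\text{on }\Gamma_c,\text{ for all }\alpha .
\end{equation}
Taking $a>|\alpha|$ and letting $X\to0$ then gives \eqref{goal}.

Let $X=(\zeta,\zeta')\in\Gamma_{c/2}$. Apply the operators with kernels $F$ and $\mathcal L_jF$ to the characteristic function of a ball about $\zeta'$ of radius comparable to $|X|$. Both kernels are holomorphic in the second variable, so the mean value property gives
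\begin{equation}\label{tested}
\|F(\cdot,\zeta')\|_{L^2(\mathcal R)}+\|\mathcal L_jF(\cdot,\zeta')\|_{L^2(\mathcal R)}\lesssim|X|^{-n}.
\end{equation}
Averaging over a ball about $\zeta$ gives $|F(X)|\lesssim|X|^{-2n}$. By Cauchy's estimates, \eqref{boot} holds for $a<-2n$.

Suppose that \eqref{boot} holds for $a$, and take a positive integer $L>a+2n+1$. We decrease $c$ a finite number of times in what follows. Average the holomorphic function
\[
\partial_{\zeta_j}^LF=\mathcal L_jF-\sum_\alpha c_\alpha\partial_\zeta^\alpha F
\]
over a ball about $\zeta$ of radius comparable to $|X|$. By \eqref{tested}, the first term contributes $O(|X|^{-2n})$. By \eqref{boot} and the bounds on $c_\alpha$, the sum contributes $O(|X|^{a+1-L})$. The same argument applies in $\zeta'$. Thus
\[
|\partial_{X_i}^LF(X)|\lesssim|X|^{a+1-L}\qquad\text{for }i\in J' .
\]
Let $m=2nL$ and $\partial_{\mathbf v}=\sum_{i\in J'}\partial_{X_i}$. Every monomial in $\partial_{\mathbf v}^m$ is divisible by some $\partial_{X_i}^L$ with $i\in J'$. Cauchy's estimates therefore give
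\[
|\partial_{\mathbf v}^m\partial^\alpha F(X)|\lesssim|X|^{a+1-m-|\alpha|}\qquad\text{on }\Gamma_c .
\]
For $X\in\Gamma_{c/2}$ we expand $\partial^\alpha F$ to order $m$ along the segment from $X+\frac c2\mathbf v$ to $X$. All derivatives are bounded at the initial point, so
\[
|\partial^\alpha F(X)|\lesssim1+\int_0^{c/2}t^{m-1}(|X|+t)^{a+1-m-|\alpha|}\,dt\lesssim1+|X|^{a+1-|\alpha|}.
\]
No logarithm occurs, because $a$ is not an integer. This is \eqref{boot} for $a+1$. The proof of \eqref{Kest} is complete.

\section{Estimates of the projection and of the solution operator}\label{secLp}

We keep the notation of the last section. For $i\in I\subset\{1,\dots,k\}$ put
\[
\mathcal K_{i,I}(z,w)=\Phi_i^{|I|-n}\prod_{j\in I}\Phi_j^{-2}.
\]
Then $(\ell_1\cdots\ell_n)^{-2}=\mathcal K_{i,I}$ when $\Phi_i=\Phi$ and $I=\{j:\Phi_j\le\Phi^{1/2}\}$. Hence \eqref{Kest} gives
\begin{equation}\label{sumK}
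|\partial_z^\alpha K_\Omega|\lesssim\Phi^{-|\alpha|}\sum_{i,I}\mathcal K_{i,I}.
\end{equation}
Let $U$ be a small neighborhood of $0$ and let $z\in U$. The functions
\[
s_j=y_j(w),\quad t_j=\operatorname{Im}\big(\partial y_j(z)\cdot(w-z)\big)\quad(j\in I),\qquad
w'=\big(\partial y_l(z)\cdot(w-z)\big)_{l\notin I}
\]
are coordinates for $w\in U$, with Jacobian bounded above and below. Here $w'\in\C^{n-|I|}$. In these coordinates
\begin{equation}\label{coords}
\Phi_j\gtrsim y_j(z)+s_j+|t_j|+|w'|^2\qquad(j\in I).
\end{equation}

\begin{proof}[End of the proof of Main Theorem \ref{mainK}]
It remains to prove the lower bound on the diagonal. Let $i$ and $I$ correspond to the pair $(z,z)$, and let $r_j=|\rho_j(z)|$. Consider the Levi polynomials
\[
F_j(w)=2r_j-2\,\partial\rho_j(z)\cdot(w-z)-\sum_{a,c}\frac{\partial^2\rho_j}{\partial z_a\partial z_c}(z)(w_a-z_a)(w_c-z_c).
\]
If $\epsilon$ was chosen small enough in Lemma \ref{model}, strict plurisubharmonicity gives $\re F_j(w)\gtrsim r_j+|\rho_j(w)|+|w-z|^2$ on $D$. Hence $|F_j|\gtrsim\Phi_j(z,\cdot)$ on $U\cap D$, and $|F_j|\gtrsim1$ on $D\setminus U$ for $z$ near $0$. The holomorphic function $f=\prod_{j\in I}(2r_j/F_j)^{n+2}$ satisfies $f(z)=1$. By \eqref{coords},
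\[
\|f\|_{L^2(D)}^2\lesssim r_i^{\,n-|I|}\prod_{j\in I}r_j^2 .
\]
Thus $K(z,z)\gtrsim\mathcal K_{i,I}(z,z)$. The right-hand side tends to infinity as $z\to0$, so by \eqref{Kloc} the same bound holds for $K_\Omega$ near $0$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mainLp}]
By Main Theorem \ref{mainL2}, $K_\Omega$ is smooth on $\overline\Omega\times\overline\Omega$ off the boundary diagonal. Using a partition of unity, we need only consider $z,w\in U\cap\Omega$, with $U$ as above.

Let $0<a<1$. We use \eqref{coords}, keeping the term $|w'|^2$ only in $\Phi_i$, and integrate first in $w'$. This gives
\begin{align*}
\int_{U\cap\Omega}\mathcal K_{i,I}(z,w)\prod_{j\in I}y_j(w)^{-a}\,dV(w)
&\lesssim\prod_{j\in I}\int_0^\infty\!\!\int_{\mathbb R}\frac{s_j^{-a}\,dt_j\,ds_j}{(y_j(z)+s_j+|t_j|)^2}\\
&\lesssim\prod_{j\in I}y_j(z)^{-a}.
\end{align*}
Since $\mathcal K_{i,I}(z,w)\simeq\mathcal K_{i,I}(w,z)$, Schur's test shows that $\mathcal K_{i,I}$ defines a bounded operator on $L^p(U\cap\Omega)$ for $1<p<\infty$. By \eqref{sumK}, so does $|K_\Omega|$.

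Now let $f\in C^\infty(\overline\Omega)$ be supported in $U$. Put $\delta=\min_{j\le k}y_j$ and $Z=Z_1+\cdots+Z_k$. The function $\delta$ is Lipschitz, vanishes on $U\cap\partial\Omega$, and satisfies $Z\delta=1$ almost everywhere. For $z\in\Omega$, the function $K_\Omega(z,\cdot)$ is smooth on $\overline\Omega$ and is annihilated by $Z$. Integrating by parts $s$ times, we obtain
\[
P_\Omega f(z)=\frac{(-1)^s}{s!}\int_\Omega K_\Omega(z,w)\,\delta(w)^s\,(Z+\operatorname{div}Z)^sf(w)\,dV(w).
\]
Since $\delta(w)\le\Phi(z,w)$, \eqref{sumK} gives $|\partial_z^\alpha K_\Omega|\,\delta(w)^s\lesssim\sum\mathcal K_{i,I}$ for $|\alpha|\le s$. Hence
\[
\|\partial^\alpha P_\Omega f\|_{L^p(U\cap\Omega)}\lesssim\|f\|_{W^{s,p}(\Omega)}.
\]
As $\Omega$ is Lipschitz, $C^\infty(\overline\Omega)$ is dense in $W^{s,p}(\Omega)$, and the theorem follows.
\end{proof}

We close with two consequences.

\begin{cor}
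Let $\Omega$ be a transversal intersection of smoothly bounded strictly pseudoconvex domains, with generic corners. For $0<\alpha<1/2$ and every bounded $\db$-closed $f\in C^\infty_{(0,1)}(\Omega)$,
\[
\|\db^*Nf\|_{C^\alpha(\overline\Omega)}\lesssim\|f\|_{L^\infty(\Omega)} .
\]
\end{cor}

\begin{proof}
Take $\alpha<t<\alpha'<1/2$. Range and Siu \cite{RS} construct a solution of $\db u=f$ with $\|u\|_{C^{\alpha'}}\lesssim\|f\|_{L^\infty}$, and $\db^*Nf=u-P_\Omega u$. For large $p$ we have $C^{\alpha'}\subset W^{t,p}\subset C^\alpha$. By Main Theorem \ref{mainLp} and interpolation, $P_\Omega$ is bounded on $W^{t,p}$.
\end{proof}

Chakrabarti and Verma \cite{CV} proved that a biholomorphic map between pseudoconvex domains with generic corners, both satisfying Condition R, extends to a diffeomorphism of the closures. Main Theorem \ref{mainL2} supplies their hypothesis.

\begin{cor}
Let $\Omega$ and $\Omega'$ be intersections of smoothly bounded pseudoconvex domains of finite type, with generic corners in the sense of \cite{CV}. Then every biholomorphic map $\Omega\to\Omega'$ extends to a smooth diffeomorphism $\overline\Omega\to\overline{\Omega'}$.
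\end{cor}

For strictly pseudoconvex faces, such extension was obtained by Forstneri\v c \cite{Fo} by means of a reflection principle.

\end{document}
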